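# Twisted and untwisted quantum affine algebras have equivalent tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monoidal category of finite-dimensional type 1 modules over the quantum affine algebra of type $X_N^{(r)}$, with its Drinfeld–Jimbo coproduct, depends neither on the twist $r$ nor on $q$, provided $q$ is not a root of unity. It is also monoidally equivalent to the category of finite-dimensional modules over the Yangian of type $X_N$. In particular, Hernandez's isomorphism between twisted and untwisted Grothendieck rings lifts to a monoidal equivalence.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra of type $X_N$. A *model of type $\mathfrak g$* is one of the following Hopf algebras, with its standard coproduct.

- **(Q)** The quantum loop algebra $U_q(L\mathfrak g^\sigma)$ of type $X_N^{(r)}$. Here $\sigma$ is a diagram automorphism of order $r\in\{1,2,3\}$, and $q\in\mathbb C^\times$ is not a root of unity.
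- **(Y)** The Yangian $Y(\mathfrak g)$. In this case we put $\sigma=1$ and $r=1$.

For a model $U$, let $\mathcal C(U)$ be the monoidal category of finite-dimensional $U$-modules, of type 1 in case (Q).

The inclusion $L\mathfrak g^\sigma\subset L\mathfrak g$ has no known quantum analogue, yet the twisted and untwisted representation theories look alike. We settle the question of whether the two categories are equivalent.

### Previous results

*Characters.* Hernandez [H1] constructed an isomorphism $\pi:K_0(\mathcal C_{\mathbb Z})\to K_0(\mathcal C_{\mathbb Z}^\sigma)$ between the Grothendieck rings of the untwisted and twisted Hernandez–Leclerc categories. The conjecture that $\pi$ preserves simple classes was proved by Fujita and Qin [FQ] for the classical types with $r=2$, and by Neguț and Wang [NW] in general. Neguț and Wang write that the relation between the module categories "remains mysterious", and list the construction of a functor inducing $\pi$ as an open direction.

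*Subcategories.* The Schur–Weyl functors of Kang, Kashiwara, Kim and Oh [KKKO] relate both sides to quiver Hecke algebras. By theorems of Fujita [Fu] and Naoi [Na], such functors identify the twisted and untwisted subcategories $\mathcal C_Q$. These subcategories contain only finitely many fundamental modules.

*Untwisted types.* Gautam and Toledano Laredo [GTL1] identified $\mathcal C(U_q(L\mathfrak g))$, as an abelian category, with a subcategory of $\mathcal C(Y(\mathfrak g))$. In [GTL2] they gave their functor a *meromorphic* tensor structure for the *Drinfeld* coproducts. Together with [EKP, GTLW], this gives a meromorphic tensor structure for the standard coproducts. The absence of poles is conjectured in [GTL2, §2.13].

### New results

**Theorem.** *Let $U$ and $U'$ be any two models of the same type $\mathfrak g$. There is an isomorphism of categories*
$$F:\mathcal C(U)\longrightarrow\mathcal C(U')$$
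*which is the identity on underlying vector spaces and linear maps, and there are natural isomorphisms*
$$J_{V,W}:FV\otimes FW\longrightarrow F(V\otimes W)$$
*making $F$ a monoidal functor. The functor preserves $\ell$-weight spaces and, in the labelling of §3, $q$-characters.*

**Corollary.**

1. *In every twisted type, $\pi$ is induced by a monoidal equivalence $\mathcal C_{\mathbb Z}\simeq\mathcal C_{\mathbb Z}^\sigma$.*
2. *For simple $V,W$, the normalized $R$-matrices of $(V,W)$ and $(FV,FW)$ have poles of the same order at zero spectral shift.*

Thus Ext groups, duals, and the submodule lattices of all tensor products are the same in all models. To my knowledge, the twisted–untwisted equivalence is new even for abelian categories, and the monoidal statement for general $\mathfrak g$ is new even for $r=1$.

We treat only finite-dimensional modules, not the shifted category $\mathcal O$ also considered in [NW]. Our pair $(F,J)$ depends on choices, and we do not compare it with the particular normalization in [GTL2].

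### Method

We use the key idea of [GTL2]. One multiplies the Drinfeld currents by functions of the commuting currents, and compensates on tensor products by an abelian twist that solves a difference equation governed by the quantum Cartan matrix. We solve this equation in the formal neighbourhood of a discrete set of spectral parameters, where the twist $\sigma$ contributes only units.

To reach the standard coproduct, we block-diagonalize the commuting currents by a unitriangular operator, an idea found in [KT, EKP, GTLW, H2]. This operator has poles in the spectral parameter. We show that the poles cancel between the two models, because a leading polar coefficient would be a highest weight vector of negative height in a finite-dimensional module. The same observation proves the Serre relations, naturality and associativity.

## 2. The algebras and a vanishing lemma

### 2.1. Drinfeld currents

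Let $I$ index the simple roots of $\mathfrak g$, and put $b_{ij}=(\alpha_i,\alpha_j)=d_ia_{ij}$, with $d_i=1$ for short roots. In case (Q), fix $\log q$ and a primitive $r$-th root of unity $\omega$. In case (Y), take $\hbar=2$ and $\omega=1$. When two formulas are separated by "or", the first refers to (Q) and the second to (Y).

Let $\Sigma=I\times\mathbb C^\times$ or $I\times\mathbb C$, with ring of regular functions $\mathcal O$ and one-form $\eta=dz/z$ or $dz$. Let $\sigma$ act by $\sigma(i,z)=(\sigma i,\omega z)$, and put $T\varphi=\sum_{m\bmod r}\varphi\circ\sigma^m$. For $\mathbf z=(i,z)$ and $\mathbf w=(j,w)$, set
$$g(\mathbf z,\mathbf w)=\frac{q^{b_{ij}}z-w}{z-q^{b_{ij}}w}\quad\text{or}\quad\frac{z-w+b_{ij}}{z-w-b_{ij}},$$
$$\upsilon(\mathbf z,\mathbf w)=\Big(\frac{q^{d_i}z-q^{-d_i}w}{z-w}\Big)^{\delta_{ij}}\quad\text{or}\quad\Big(\frac{z-w+2d_i}{z-w}\Big)^{\delta_{ij}},$$
$$G(\mathbf z,\mathbf w)=\prod_{m\bmod r}g(\mathbf z,\sigma^m\mathbf w),\qquad \Upsilon(\mathbf z,\mathbf w)=\prod_{m\bmod r}\upsilon(\mathbf z,\sigma^m\mathbf w).$$
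Both $G$ and $\Upsilon$ are $\sigma$-invariant in each variable.

The algebra $U$ is generated by the Drinfeld generators $x^\pm_{i,k}$ and the coefficients of series $\psi_i^\pm(z)\in U[[z^{\mp1}]]$. In case (Y) only $\psi_i^+$ is present. Define linear maps $\varphi\mapsto x^\pm[\varphi]$ on $\mathcal O$ by $x^\pm[z^k1_i]=x^\pm_{i,k}$. After rescaling the $x_{i,k}^-$ by constants depending on $i$, the following relations hold; see [W, §2] and [GTL2, §3].

- **(R0)** The coefficients of the $\psi_i^\pm$ commute. Their constant terms are mutually inverse elements $K_i^{\pm1}$ in case (Q), and $1$ in case (Y). Moreover $\psi^\pm_{\sigma i}(\omega z)=\psi_i^\pm(z)$ and $x^\pm[\varphi\circ\sigma]=x^\pm[\varphi]$.
- **(R1)** $\operatorname{Ad}(\psi_i^\epsilon(z))\,x^\pm[\varphi]=x^\pm[G((i,z),\cdot)^{\pm1}\varphi]$, expanded at $z=\infty$ if $\epsilon=+$ and at $z=0$ if $\epsilon=-$.
- **(R2)** $[x^+[\varphi],x^-[\chi]]$ is the coefficient of $dz/z$ in $\sum_i\varphi_i\,(T\chi)_i\,(\psi_i^+-\psi_i^-)\,\eta$. In case (Y), omit $\psi_i^-$.

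Grade $U=\bigoplus U_n$ by $\deg x^\pm=\pm1$ and $\deg\psi=0$. Let $U^\pm$ and $U^0$ be generated by the $x^\pm$ and the coefficients of the $\psi$, respectively. We use two standard facts.

**(F1) Triangular decomposition.** Multiplication $U^+\otimes U^0\otimes U^-\to U$ is bijective, and $U^0$ has no relations other than those in (R0). See [Be, Da00, Da15], [W, §2] and, for Yangians, [Le].

**(F2) Triangularity of the coproduct.** With
$$\Delta x^+_{i,0}=x^+_{i,0}\otimes1+K_i\otimes x^+_{i,0},\qquad \Delta x^-_{i,0}=x^-_{i,0}\otimes K_i^{-1}+1\otimes x^-_{i,0},$$
where $K_i=1$ in case (Y), we have coefficientwise
$$\Delta\psi_i^\pm(z)\in\psi_i^\pm(z)\otimes\psi_i^\pm(z)+\sum_{n>0}U_{-n}\otimes U_n .$$
See [Da98], [Da00, §7.1], [W, §3] and, for Yangians, [Kn, GTLW].

Damiani works over $\mathbb C(q)$. We use these facts for $q$ not a root of unity, as in [W].

Put $r_i=r$ if $\sigma i=i$, and $r_i=1$ otherwise. By (R0), $x^\pm_{i,k}=0$ unless $r_i\mid k$. In case (Q), a suitable multiple $t_{i,\pm}$ of the coefficient of $z^{\mp r_i}$ in $\log(K_i^{\mp1}\psi_i^\pm)$ satisfies
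$$[t_{i,\pm},x^\epsilon_{i,k}]=\epsilon\,x^\epsilon_{i,k\pm r_i}.\tag{1}$$
Indeed, up to sign, the constant produced by (R1) is $(q-q^{-1})(q+1+q^{-1})$ if $i$ is adjacent to $\sigma i$, and $q^{2d_ir_i}-q^{-2d_ir_i}$ otherwise. Both are nonzero. In case (Y), a multiple $t_{i,+}$ of the coefficient of $z^{-2}$ in $\log\psi_i^+$ satisfies (1).

By (F2), these elements are primitive modulo $\sum_{n>0}U_{-n}\otimes U_n$. Induction using (1) therefore gives
$$\Delta x^+[\varphi]\in x^+[\varphi]\otimes1+\sum_{n>0}U_{1-n}\otimes U_n,\qquad \Delta x^-[\varphi]\in1\otimes x^-[\varphi]+\sum_{n>0}U_{-n}\otimes U_{n-1}.\tag{2}$$

### 2.2. The vanishing lemma

Let $\widetilde U$ be the algebra presented by (R0)–(R2) alone. For each $i$, the elements $x^\pm_{i,0}$, together with $K_i^{\pm1}$ in case (Q), generate a quotient of $U_v(\mathfrak{sl}_2)$ or of $U(\mathfrak{sl}_2)$. Here $v$ is a positive rational power of $q$.

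A finite-dimensional module has *type 1* if the $K_i$ are diagonalizable with eigenvalues in $q^{\mathbb Q}$. This is the usual notion, since $-1\notin q^{\mathbb Q}$. In case (Y) there is no condition.

Such a module is a sum of weight spaces $V_\mu$, where $\mu\in\sum\mathbb Q\alpha_i$ is $\sigma$-invariant. In case (Q), $K_i$ acts on $V_\mu$ by $q^{r(\mu,\alpha_i)}$. In case (Y) these are the usual weights. Define the *degree* of $V_\mu$ to be the height of $\mu$. Then $x^\pm[\varphi]$ has degree $\pm1$.

**Lemma 1.** *Let $V,W$ be finite-dimensional type 1 $\widetilde U$-modules, and let $S:V\to W$ be linear of degree $n$. If $n<0$ and $S$ commutes with all $x^+_{i,0}$, then $S=0$. The same holds if $n>0$ and $S$ commutes with all $x^-_{i,0}$.*

*Proof.* We prove the first statement; the second is symmetric. We may assume that $S\neq0$ has a weight $\mu$. Put $e=x^+_{i,0}$. For the coproduct $e\mapsto e\otimes K_i+1\otimes e$ of the $i$-th rank one algebra, $e$ acts on $\operatorname{Hom}(V,W)$ by $S\mapsto(eS-Se)K_i^{-1}$. So $S$ is a highest weight vector in a finite-dimensional module, and $(\mu,\alpha_i)\ge0$. This holds for every $i$. Hence $\mu$ is dominant, and its height $n$ is nonnegative. ∎

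The lemma also applies to elements of $\operatorname{Hom}(V,W)\otimes E$ for any vector space $E$. We use it in this form for one factor of a tensor product, and after extension of scalars.

**Lemma 2.** *Every finite-dimensional type 1 $\widetilde U$-module is a $U$-module.*

*Proof.* The relations give $\widetilde U=\widetilde U^+\widetilde U^0\widetilde U^-$. By (F1), $\widetilde U^0\cong U^0$, and the kernel of $\widetilde U\to U$ is generated by the graded spaces $\mathcal I^\pm=\ker(\widetilde U^\pm\to U^\pm)$.

We show by induction that $\mathcal I_n^+$ acts by zero, starting from $\mathcal I_0^+=0$. Let $S\in\mathcal I^+_n$ with $n>0$. The commutator $[S,x^-_{i,0}]$ lies in $\widetilde U^+_{n-1}\widetilde U^0$ and vanishes in $U$. By (F1) it lies in $\mathcal I^+_{n-1}\widetilde U^0$, so it acts by zero. By Lemma 1, $S$ acts by zero. The argument for $\mathcal I^-$ is symmetric. ∎

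## 3. Local description of modules

### 3.1. A common set of spectral points

Choose $\varepsilon:I\to\mathbb Z/2$ with $\varepsilon_i-\varepsilon_j\equiv b_{ij}$ for adjacent $i,j$. Since the Dynkin diagram is a tree, $\varepsilon$ exists and is unique up to a constant. Put $\widehat I=\{(i,n)\in I\times\mathbb Z:n\equiv\varepsilon_i\}$. The *blocks*
$$\Sigma_a=\{(i,aq^n):(i,n)\in\widehat I\}\quad\text{or}\quad\{(i,a+n):(i,n)\in\widehat I\}$$
partition $\Sigma$. The group $\langle\sigma\rangle$ permutes them, and does so freely because $q$ is not a root of unity.

In every model there are continuum many orbits of blocks. Fix a set $\Lambda$ of this cardinality, and in each model choose representatives $\Sigma_{a_\lambda}$, $\lambda\in\Lambda$. Then the set
$$X=\Lambda\times\widehat I,$$
which is independent of the model, labels $\Sigma/\langle\sigma\rangle$. For $p=(\lambda,i,n)$ put
$$\tau p=(\lambda,i,n+2d_i),\qquad p(u)=(i,a_\lambda q^ne^u)\quad\text{or}\quad(i,a_\lambda+n+u).$$
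Here $u$ is a formal local coordinate, and $\eta=du$.

Define Laurent series in one variable by $G_{pp'}(u-v)=G(p(u),p'(v))$ and $\Upsilon_{pp'}(u-v)=\Upsilon(p(u),p'(v))$. The functions $g$ and $\upsilon$ have zeros or poles only at pairs of points in the same block. Hence the factors with $m\ne0$ in $G_{pp'}$ and $\Upsilon_{pp'}$ are units. For $p=(\lambda,i,n)$ and $p'=(\lambda',j,n')$ we get
$$\operatorname{ord}\Upsilon_{pp'}=\delta_{\tau p,p'}-\delta_{pp'},\qquad \nu_{pp'}:=\operatorname{ord}G_{pp'}=\delta_{\lambda\lambda'}(\delta_{n,n'-b_{ij}}-\delta_{n,n'+b_{ij}}).\tag{3}$$
These orders do not depend on the model. Moreover
$$G_{pp'}(u)\,G_{p'p}(-u)=1,\qquad G_{pp}(0)=-1.\tag{4}$$
The first identity follows from $g(\mathbf z,\mathbf w)g(\mathbf w,\mathbf z)=1$. For the second, $g(\mathbf z,\mathbf z)=-1$, while $g(\mathbf z,\sigma\mathbf z)=1$ if $r=2$, and $g(\mathbf z,\sigma\mathbf z)g(\mathbf z,\sigma^2\mathbf z)=g(\mathbf z,\sigma\mathbf z)g(\sigma\mathbf z,\mathbf z)=1$ if $r=3$.

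Let $L$ be the free abelian group on symbols $Y_p$, $p\in X$. For $p'=(\lambda,j,n)$ define the simple $\ell$-root
$$A_{p'}=\sum_pC_{pp'}Y_p:=Y_{p'}+Y_{\tau p'}-\sum_{i\ne j}\ \sum_{0\le k<-a_{ij}}Y_{(\lambda,\,i,\,n-b_{ij}-2kd_i)}.\tag{5}$$
A telescoping product gives the first identity below, and taking orders gives the second:
$$G(\mathbf z,p'(v))=\prod_p\Upsilon(\mathbf z,p(v))^{C_{pp'}},\qquad \nu_{pp'}=C_{\tau p,p'}-C_{pp'}.\tag{6}$$

### 3.2. Localization

A *distribution* on a finite-dimensional space $V$ is an element $x(v)$ of $\operatorname{End}(V)((v))/\operatorname{End}(V)[[v]]$. It can be multiplied by power series in $v$. We write $x[\varphi]=\operatorname{Res}\varphi(v)x(v)\,dv$ for $\varphi\in\mathbb C[[v]]$.

A *local system* on $V$ consists of a commutative subalgebra $\mathcal A\subset\operatorname{End}V$, series $\psi_p\in\mathcal A((u))^\times$, and distributions $x_p^\pm$, almost all zero, such that
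$$\operatorname{Ad}(\psi_p(u))\,x_{p'}^\pm(v)=\mathsf G_{pp'}(u,v)^{\pm1}x^\pm_{p'}(v),\tag{L1}$$
$$[x_p^+[\varphi],x_{p'}^-[\chi]]=\delta_{pp'}\operatorname{Res}\varphi\chi\psi_p\,du.\tag{L2}$$
The index set and the *kernel* $\mathsf G_{pp'}\in\mathbb C((u))[[v]]^\times$ are part of the data.

**Lemma 3.** *An object of $\mathcal C(U)$ with underlying space $V$ is the same as the following data.*

- *A $\sigma$-invariant rational function $\psi=(\psi_i)$ on $\Sigma$ with commuting values in $\operatorname{End}V$. In case (Q), $\psi_i$ is regular at $0$ and $\infty$, and $\psi_i(\infty)=\psi_i(0)^{-1}$ is diagonalizable with eigenvalues in $q^{\mathbb Q}$. In case (Y), $\psi_i(\infty)=1$.*
- *Distributions $x_p^\pm$, $p\in X$, which together with $\psi_p(u)=\psi(p(u))$ form a local system with kernel $G_{pp'}(u-v)$.*

*The series $\psi^+$ and $\psi^-$ are the expansions of $\psi$ at $\infty$ and $0$, and*
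$$x^\pm[\varphi]=\sum_{p\in X}x_p^\pm[(T\varphi)(p(u))].\tag{7}$$
*The morphisms are the linear maps commuting with these data.*

*Proof.* Let $V$ be a module. By (1) and the Cayley–Hamilton theorem for $\operatorname{ad}t_{i,+}$, the maps $x^\pm:\mathcal O\to\operatorname{End}V$ vanish on an ideal of finite codimension. By the Chinese remainder theorem they are, uniquely, finite sums of distributions at points of $\Sigma$. Their $\sigma$-invariance gives (7).

By (R2), in case (Q) a nonzero polynomial annihilates $\psi_i^+-\psi_i^-$. In case (Y), a nonzero polynomial multiple of $\psi_i^+$ is a polynomial. In both cases the series are expansions of one rational function $\psi_i$.

It remains to compare the relations, for any operators of this form. The jets of $T\varphi$ at finitely many points of $X$ can be prescribed arbitrarily. So (R1) is equivalent to the identities
$$\operatorname{Ad}(\psi(\mathbf z))\,x^\pm_{p'}(v)=G(\mathbf z,p'(v))^{\pm1}x^\pm_{p'}(v)\tag{8}$$
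of rational functions of $\mathbf z$. These are equivalent to their expansions (L1). By the residue theorem and $\sigma$-invariance, the right side of (R2) is
$$\sum_{\mathbf z\in\Sigma}\operatorname{Res}_{\mathbf z}\varphi\,(T\chi)\,\psi\,\eta=\sum_{p\in X}\operatorname{Res}_{p(0)}(T\varphi)(T\chi)\,\psi\,\eta .$$
So (R2) is equivalent to (L2). Lemma 2 completes the proof. ∎

The passage from a module to its local data works over any algebraically closed field containing $\mathbb C$, with $X$ replaced by representatives of the $\sigma$-orbits of points over that field.

### 3.3. Gauge transformations

**Lemma 4.** *Consider a local system. Suppose $g_p^\pm\in\mathcal A[[u]]^\times$ and $\gamma_{pp'}\in\mathbb C[[u,v]]^\times$ satisfy $\gamma_{pp}(u,u)=1$ and*
$$\operatorname{Ad}(g_p^+(u))\,x^\pm_{p'}(v)=\gamma_{pp'}(u,v)^{\pm1}x^\pm_{p'}(v),\qquad \operatorname{Ad}(g_p^-(u))\,x^\pm_{p'}(v)=\gamma_{p'p}(v,u)^{\mp1}x^\pm_{p'}(v).$$
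*Then $g_p^+\psi_pg_p^-$ and $g_p^\pm x_p^\pm$ form a local system with kernel $\mathsf G_{pp'}(u,v)\,\gamma_{pp'}(u,v)/\gamma_{p'p}(v,u)$.*

*Proof.* Relation (L1) is immediate. Moving the factors $g^\pm$ to the left gives
$$[g_p^+(u)x_p^+(u),\,g_{p'}^-(v)x_{p'}^-(v)]=\gamma_{pp'}(u,v)\,g_p^+(u)g_{p'}^-(v)\,[x_p^+(u),x_{p'}^-(v)].$$
By (L2), for any operator-valued power series $k(u,v)$, the double residue of $k(u,v)[x_p^+(u),x_{p'}^-(v)]$ is $\delta_{pp'}\operatorname{Res}k(u,u)\psi_p(u)\,du$. This gives (L2) for the new data. ∎

We will obtain $\gamma$ as follows. Suppose $H_{pp'}\in\mathbb C[[u,v]]^\times$ satisfy $H_{pp'}(u,v)H_{p'p}(v,u)=1$ and $H_{pp}(0,0)=1$. Order the indices totally, and put
$$\gamma_{pp'}=H_{pp'}\ \ (p<p'),\qquad \gamma_{pp}=H_{pp}^{1/2},\qquad\gamma_{pp'}=1\ \ (p>p'),\tag{9}$$
where the square root has constant term $1$. Then $\gamma_{pp}(u,u)=1$ and $H_{pp'}(u,v)=\gamma_{pp'}(u,v)/\gamma_{p'p}(v,u)$.

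### 3.4. Operator-valued divisors

For $V\in\mathcal C(U)$, let $\mathcal A$ be the image of $U^0$ in $\operatorname{End}V$. A *divisor* is an $\mathcal A$-valued distribution $y$ such that $y[1]$ is diagonalizable with integer eigenvalues and $y[\varphi]$ is nilpotent whenever $\varphi(0)=0$.

For a commutative $\mathbb C$-algebra $R$ and $k\in R[[v]]^\times$, define
$$\langle y,k\rangle=k(0)^{y[1]}\exp\big(y[\log(k/k(0))]\big)\in(\mathcal A\otimes R)^\times .$$
This pairing takes sums in $y$ and products in $k$ to products. It is compatible with homomorphisms of $R$ and of $\mathcal A$. If $x$ is a distribution and $c\in\mathbb Z$, then exponentiating the commutator shows that
$$[y[\varphi],x[\chi]]=c\,x[\varphi\chi]\ \text{ for all }\varphi,\chi\quad\Longrightarrow\quad\operatorname{Ad}(\langle y,k\rangle)\,x(v)=k(v)^cx(v).\tag{10}$$

Define $D_p[\varphi]=\operatorname{Res}\varphi\,\psi_p^{-1}d\psi_p$. Almost all $D_p$ vanish. On each local factor of $\mathcal A$, with maximal ideal $\mathfrak m$, we can write
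$$\psi_p=u^n\exp\Big(\sum_{k>0}c_ku^{-k}\Big)\cdot(\text{an invertible power series}),$$
with finitely many nonzero $c_k\in\mathfrak m$. To see this, divide $\psi_p$ by its reduction modulo $\mathfrak m$ and split the logarithm of the quotient. Then $D_p[1]=n$ and $D_p[u^k]=-kc_k$. Hence $D_p$ is a divisor, and
$$\psi_p(u)\in\langle D_p,u-\cdot\,\rangle\,\mathcal A[[u]]^\times.\tag{11}$$
Taking the logarithmic derivative of (L1) in $u$, and then residues, gives
$$[D_p[\varphi],x_{p'}^\pm[\chi]]=\pm\nu_{pp'}\,x^\pm_{p'}[\varphi\chi].\tag{12}$$

The next result is an operator form of the fact that $\ell$-weights are Laurent monomials in the fundamental $\ell$-weights. For a related rationality theorem in untwisted types, see [GTL3].

**Proposition 5.** *There are unique divisors $y_p$, almost all zero, such that $D_p=y_{\tau p}-y_p$. They satisfy*
$$[y_p[\varphi],x^\pm_{p'}[\chi]]=\pm C_{pp'}\,x^\pm_{p'}[\varphi\chi],\tag{13}$$
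$$\psi(\mathbf z)=\prod_p\langle y_p,\Upsilon(\mathbf z,p(\cdot))\rangle.\tag{14}$$

*Proof.* **Step 1: for every $\tau$-orbit, $Z:=\sum_{k\in\mathbb Z}D_{\tau^kp}$ is zero.**

By (3) and (12), the operators $Z[\varphi]$ are module endomorphisms. Passing to a nonzero direct summand, we may assume that for every orbit, $Z[1]$ is a scalar $m\in\mathbb Z$. The sum of these integers over all orbits is zero, because each eigenvalue of $\psi$ has as many zeros as poles on $\Sigma$.

Fix an orbit, and abbreviate the index $\tau^kp$ to $k$. Then $\nu_{kl}=\delta_{k,l-1}-\delta_{k,l+1}$. Choose a finite set $S\subset\mathbb Z$ outside which $D_k$ and $x_k^\pm$ vanish. By (12), the divisors $M_k=\sum_{j\ge0}D_{k-1-2j}$ satisfy
$$[M_k[\varphi],x_l^\pm[\chi]]=\pm\delta_{kl}\,x_l^\pm[\varphi\chi].$$

Take any $\theta\in u\mathbb C[[u]]$ with $\theta'(0)\ne0$, and define
$$\xi(z)=\prod_l\langle D_l,\,z-l-\theta(\cdot)\rangle\in\mathcal A\otimes\mathbb C(z),\qquad \xi_k(u)=\xi(k+\theta(u)).$$
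Since $(\theta(u)-\theta(v))/(u-v)$ is a unit, (11) gives $\xi_k/\psi_k\in\mathcal A[[u]]^\times$. By (10),
$$\operatorname{Ad}(\xi_k(u))\,x_l^\pm(v)=\Big(\frac{t+1}{t-1}\Big)^{\pm1}x_l^\pm(v),\qquad t=k-l+\theta(u)-\theta(v).$$
By (3) and (4), the series $H_{kl}=\frac{t+1}{t-1}G_{kl}(u-v)^{-1}$ satisfy the hypotheses for (9). Let $\gamma$ be given by (9), and for $k\in S$ put
$$g_k^+(u)=\prod_{l\in S}\langle M_l,\gamma_{kl}(u,\cdot)\rangle,\qquad g_k^-=\frac{\xi_k}{\psi_kg_k^+}.$$
By (10) and Lemma 4, the $\xi_k$ and $\tilde x_k^\pm=g_k^\pm x_k^\pm$ form a local system indexed by $S$.

For a polynomial $P$, put
$$e_P=\sum_k\tilde x_k^+[P(k+\theta)\,\theta'],\qquad f=\sum_k\tilde x_k^-[1].$$
By (L2), $[e_P,f]$ is the sum of the finite residues of $P\xi\,dz$. This is the coefficient of $z^{-1}$ in the expansion of $P\xi$ at infinity. There we have
$$\xi(z)=z^m\big(1+hz^{-1}+\cdots\big),\qquad h=-\sum_l l\,D_l[1]-Z[\theta].$$

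If $m<0$, then $P=z^{-m-1}$ gives $[e_P,f]=1$, which is impossible by taking traces. So $m\ge0$ for every orbit, and therefore $m=0$ for every orbit.

Now $[e_1,f]=h$, and (12) gives $[h,e_1]=2e_1$ and $[h,f]=-2f$. By $\mathfrak{sl}_2$ theory, $h$ is diagonalizable. Its nilpotent part is $-Z[\theta]$, so $Z[\theta]=0$. The permitted series $\theta$ span $u\mathbb C[[u]]$. Hence $Z=0$.

**Step 2: the formulas.** Put $y_p=\sum_{k\ge1}D_{\tau^{-k}p}$. By Step 1, almost all $y_p$ vanish. Uniqueness is clear, and (13) follows from (12) and (6) by telescoping.

Both sides of (14) are $\sigma$-invariant. By (3) and (11), their ratio is regular on $\Sigma$. It is also regular at $0$ and $\infty$, so it is a constant $c_i\in\mathcal A$ on the $i$-th component. In case (Y), evaluating at $\infty$ gives $c_i=1$. In case (Q), each side takes mutually inverse values at $0$ and $\infty$, so $c_i^2=1$. Also $c_i$ is diagonalizable with eigenvalues in $q^{\mathbb Q}$. Thus $c_i=1$. ∎

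The $\ell$-weight spaces of $V$, that is, the generalized eigenspaces of $\psi$, are therefore the joint eigenspaces of the $y_p[1]$. On the space where $y_p[1]=m_p$, the $\ell$-weight is $\prod_p\Upsilon(\mathbf z,p(0))^{m_p}$. We label it by $\sum m_pY_p\in L$.

By (14) at infinity, the weight of this space is the $\sigma$-average of $\sum m_{(\lambda,i,n)}\varpi_i$, where the $\varpi_i$ are the fundamental weights of $\mathfrak g$. Averaging preserves height. We conclude:

$(\ast)$ *The zeros and poles of an $\ell$-weight determine its label. The label determines the degree, by a rule independent of the model.*

## 4. The functor

Fix two models $U$ and $U'$ of type $\mathfrak g$. Write $G'$ and $\Upsilon'$ for the functions attached to $U'$. By (3), $\Upsilon'_{pp'}/\Upsilon_{pp'}\in\mathbb C[[u]]^\times$. The following is our abelian difference equation.

**Lemma 6.** *There is a bihomomorphism $\kappa:L\times L\to\mathbb C[[u]]^\times$ such that $\kappa(A_p,A_p)(0)=1$ and*
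$$\frac{\kappa(A_p,Y_{p'})(u)}{\kappa(Y_{p'},A_p)(-u)}=\frac{\Upsilon'_{pp'}(u)}{\Upsilon_{pp'}(u)}\qquad(p,p'\in X).\tag{15}$$

*Proof.* We first extend the $A_p$ to a basis of $L$. Give $Y_{(\lambda,i,n)}$ the *position* $n-d_i$ and the *size* $|n-d_i+\frac12|$.

The first two terms of $A_{(\lambda,j,n)}$ in (5) have positions $n\pm d_j$. The other terms lie strictly between them, because $d_i(-a_{ij}-1)<d_j$. So $A_{(\lambda,j,n)}$ has a unique term of largest size. This term has coefficient $1$, and its position is $n+d_j$ if $n\ge0$ and $n-d_j$ if $n<0$. Distinct $A_p$ have distinct largest terms. Let $B$ be the set of those $Y_p$ that are not largest terms. By induction on size, $\{A_p\}\sqcup B$ is a basis of $L$.

Let $E_p:L\to\mathbb C[[u]]^\times$ be the homomorphism $Y_{p'}\mapsto\Upsilon'_{pp'}/\Upsilon_{pp'}$. By (6), $E_p(A_{p'})=G'_{pp'}/G_{pp'}$. By (4), we may apply (9) to these series evaluated at $u-v$. This gives series $\gamma_{pp'}(u-v)$. Define
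$$\kappa(A_p,A_{p'})=\gamma_{pp'},\qquad\kappa(A_p,b)=E_p(b),\qquad\kappa(b,\cdot)=1\qquad(b\in B).$$
The identity $\kappa(A_p,c)(u)/\kappa(c,A_p)(-u)=E_p(c)(u)$ holds for each basis element $c$. Hence it holds for all $c\in L$. ∎

For $V\in\mathcal C(U)$, put
$$g_p^+(u)=\prod_{p'}\langle y_{p'},\kappa(A_p,Y_{p'})(u-\cdot)\rangle,\qquad g_p^-(u)=\prod_{p'}\langle y_{p'},\kappa(Y_{p'},A_p)(\cdot-u)\rangle^{-1}.$$
Using the points $p(\cdot)$ of the model $U'$, define
$$\psi'(\mathbf z)=\prod_p\langle y_p,\Upsilon'(\mathbf z,p(\cdot))\rangle,\qquad x_p'^{\,\pm}=g_p^\pm x_p^\pm.\tag{16}$$

**Proposition 7.** *The formulas (16) define a $U'$-module $FV$ on the space $V$. The functor $F$ is an isomorphism of categories. It preserves the divisors $y_p$, and hence the $\ell$-weight spaces, their labels and their degrees.*

*Proof.* The function $\psi'$ is rational and $\sigma$-invariant. It has the normalization required in Lemma 3, because the nontrivial factors $\upsilon'$ take the values $q'^{\,d_i}$ at $z=\infty$ and $q'^{\,-d_i}$ at $z=0$ in case (Q), and the value $1$ at $z=\infty$ in case (Y).

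By (14) and (15), $\psi'_p=g_p^+\psi_pg_p^-$. By (10) and (13), Lemma 4 applies with $\gamma_{pp'}(u,v)=\kappa(A_p,A_{p'})(u-v)$. The new kernel is $G'_{pp'}(u-v)$. So $FV\in\mathcal C(U')$ by Lemma 3. Module maps commute with all the operators used, so $F$ is a functor.

Since the $g_p^\pm$ are units of $\mathcal A[[u]]$, the divisors $D_p$ are unchanged, and so are the $y_p$. The same construction from $U'$ to $U$, using $\kappa^{-1}$, is therefore inverse to $F$. ∎

**Spectral shifts.** Let $V_s=V[[s]]$, with the action obtained by replacing $\psi(z)$ and $x^\pm[\varphi(z)]$ with
$$\psi(ze^{-s}),\ \ x^\pm[\varphi(ze^s)]\qquad\text{or}\qquad\psi(z-s),\ \ x^\pm[\varphi(z+s)].$$
The operators $x^\pm_{i,0}$ are unchanged. Each quotient $V_s/s^k$ is an object of $\mathcal C(U)$, with local data $\psi_p(u-s)$, $x_p^\pm[\varphi(u+s)]$ and $y_p[\varphi(u+s)]$.

The series $\kappa$ are evaluated only at differences of coordinates, so $g_p^\pm(u)$ becomes $g_p^\pm(u-s)$. Thus
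$$F(V_s/s^k)=(FV)_s/s^k.\tag{17}$$
We define $F(V_s\otimes W)$ as the inverse limit of the modules $F((V_s/s^k)\otimes W)$. It is a $\mathbb C[[s]]$-linear action of $U'$ on $(V\otimes W)[[s]]$.

## 5. The abelian twist

Let $m\in\{2,3\}$. A linear map between $m$-fold tensor products has components of multidegree $(n_1,\dots,n_m)$. Call $n_1-n_m$ the *level* of such a component.

Suppose that in an action on a tensor product, $\psi$ has only components of level $\le0$, and $x^\pm$ only components of level $\le1$. We call the level $0$ part of $\psi$ and the level $1$ parts of $x^\pm$ the *leading terms*. Whenever we speak of leading terms, these level bounds are included.

By (F2), (2) and coassociativity, the leading terms of $V_1\otimes\dots\otimes V_m$ are
$$\psi\otimes\dots\otimes\psi,\qquad x^+\otimes1\otimes\dots\otimes1,\qquad1\otimes\dots\otimes1\otimes x^-.\tag{18}$$
The same holds for the $x_p^\pm$, since on any finite set of modules $x_p^\pm[\varphi]$ agrees with a single global element $x^\pm[\tilde\varphi]$.

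For two divisors $y,y'$ and $k\in\mathbb C[[u,v]]^\times$, put
$$\langle y\otimes y',k\rangle=k(0,0)^{y[1]\otimes y'[1]}\exp\big((y\otimes y')[\log(k/k(0,0))]\big).$$
Define
$$J^0_{V,W}=\prod_{p,p'}\big\langle y_p\otimes y_{p'},\ \kappa(Y_p,Y_{p'})(u-v)\big\rangle\in GL(V\otimes W).$$
This is a finite product. It is natural in $V$ and $W$, and has bidegree $(0,0)$. On three factors, put $J^0=J^0_{12}J^0_{13}J^0_{23}$.

**Lemma 8.** *Let $\rho$ be the action of $U'$ on $F(V_1\otimes\dots\otimes V_m)$. Then $(J^0)^{-1}\rho\,J^0$ has the same leading terms as $FV_1\otimes\dots\otimes FV_m$.*

*Proof.* Taking the level $0$ part is a homomorphism on the algebra of operators of level $\le0$. By (18), it sends the divisor $D_p$ of the tensor product to the sum of the divisors $D_p$ of the factors. The same then holds for $y_p$. Consequently it sends $g_p^\pm$ to $g_p^\pm\otimes\dots\otimes g_p^\pm$, and $\psi'$ to $\psi'\otimes\dots\otimes\psi'$.

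The leading terms of $\rho(x_p'^{\,+}(u))$ and $\rho(x_p'^{\,-}(u))$ are therefore
$$x_p'^{\,+}(u)\otimes g_p^+(u)\otimes\dots\otimes g_p^+(u),\qquad g_p^-(u)\otimes\dots\otimes g_p^-(u)\otimes x_p'^{\,-}(u).$$
On the other hand, exponentiating (13) as in (10) gives
$$\operatorname{Ad}(J^0_{V,W})\big(x_p'^{\,+}(u)\otimes1\big)=x_p'^{\,+}(u)\otimes g_p^+(u),$$
$$\operatorname{Ad}(J^0_{V,W})\big(1\otimes x_p'^{\,-}(u)\big)=g_p^-(u)\otimes x_p'^{\,-}(u).$$
Finally, $J^0$ commutes with $\psi'$ and $g_p^\pm$ in each factor. The lemma follows. ∎

## 6. Leading terms determine the tensor product

In this section we work in a single model $U$. Fix $V,W\in\mathcal C(U)$. An operator on $V\otimes W$ is *unitriangular* if it equals $1$ plus components of bidegrees $(-n,n)$ with $n>0$. Conjugation by such an operator preserves leading terms.

A $\mathbb C[[s]]$-linear action of $U$ on $(V\otimes W)[[s]]$ is *admissible* if it is graded for the total degree and has the same leading terms as $V_s\otimes W$.

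**Proposition 9.** *Any two admissible actions $\rho_1,\rho_2$ are conjugate by a unitriangular element of $\operatorname{End}(V\otimes W)[[s]]$.*

*Proof.* Let $\mathbb K=\mathbb C((s))$. Call a point of $\Sigma(\overline{\mathbb K})$ *constant* if it lies in $\Sigma(\mathbb C)$.

**Step 1: normalizing $\psi$ over $\mathbb K$.** Let $\rho$ be admissible, and let $V_n$ be the degree $n$ part of $V$. The commuting operators $\rho(U^0)$ preserve the filtration by the spaces $\bigoplus_{n'\le n}V_{n'}\otimes W\otimes\mathbb K$.

On the $n$-th quotient, the joint eigenvalues of $\psi$ have the form $\chi_1^s\chi_2$. Here $\chi_1^s$ is the shift of an $\ell$-weight of $V_n$, and $\chi_2$ is an $\ell$-weight of $W$. The zeros and poles of $\chi_2$ are constant, and those of $\chi_1^s$ are not. By $(\ast)$, the nonconstant zeros and poles of a joint eigenvalue determine the degree in $V$, and the constant ones determine the degree in $W$.

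In particular, different quotients have disjoint joint spectra. So the sum of the generalized eigenspaces belonging to the $n$-th quotient maps isomorphically onto that quotient. The inverses of these isomorphisms preserve total degree, because $\rho(U^0)$ does. Together they form a unitriangular operator over $\mathbb K$ which conjugates $\rho(\psi)$ to its leading term.

**Step 2: the normalized action is unique.** Suppose now that $\rho(\psi)$ equals its leading term. Over $\overline{\mathbb K}$, decompose $\rho(x^\pm)$ into local distributions $x_{\mathbf w}^\pm$, as in Lemma 3.

Suppose $x^\pm_{\mathbf w}$ has a nonzero block from the generalized eigenspace of $\chi$ to that of $\chi'$. Let $B$ be the coefficient of the highest-order pole of this block. By (8),
$$\operatorname{Ad}(\psi(\mathbf z))B=G(\mathbf z,\mathbf w)^{\pm1}B .$$
Hence $\chi'=\chi\,G(\cdot,\mathbf w)^{\pm1}$. The zeros and poles of $G(\cdot,\mathbf w)$ are all constant if $\mathbf w$ is constant, and all nonconstant otherwise. By Step 1, $x^\pm_{\mathbf w}$ preserves the degree in $V$ in the first case, and the degree in $W$ in the second.

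Write $\rho(x^\pm)=a^\pm+b^\pm$, where $a^\pm$ collects the nonconstant points and $b^\pm$ the constant ones. Then $a^\pm$ has bidegree $(\pm1,0)$, and $b^\pm$ has bidegree $(0,\pm1)$. The prescribed leading terms force
$$a^+=x^+|_{V_s}\otimes1,\qquad b^-=1\otimes x^-|_W.$$
By (L2), the commutators $[a^+[\varphi],a^-[\varphi']]$ and $[b^+[\varphi],b^-[\varphi']]$ are determined by $\psi$.

Compare two normalized actions. The difference of their operators $a^-[\varphi]$ commutes with every $x_{i,0}^+\otimes1$ and has degree $-1$ in $V$. The difference of their operators $b^+[\varphi]$ commutes with every $1\otimes x_{i,0}^-$ and has degree $1$ in $W$. Both differences vanish by Lemma 1, so the two actions coincide.

Therefore there is a unitriangular $N(s)$ over $\mathbb K$ with $\rho_2N=N\rho_1$.

**Step 3: $N$ has no pole.** Suppose $N$ has a pole of order $k>0$, and put $f=(s^kN)|_{s=0}\ne0$. The bidegree $(0,0)$ part of $N$ is $1$. So $f=\sum_{n>0}f_n$, with $f_n$ of bidegree $(-n,n)$. At $s=0$ we have
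$$\rho_2(x^+_{i,0})\,f=f\,\rho_1(x^+_{i,0}).$$
Take the least $n$ with $f_n\ne0$, and compare the components of degree $1-n$ in $V$. This gives $[x^+_{i,0}\otimes1,f_n]=0$ for all $i$. By Lemma 1, $f_n=0$, a contradiction.

Thus $N$ is regular. Since $N-1$ is nilpotent, $N^{-1}$ is regular too. ∎

## 7. Proofs of the main results

### Proof of the Theorem

Proposition 7 provides $F$. It remains to construct $J$ and check its properties.

Let $J^0(s)$ be the limit of the operators $J^0_{V_s/s^k,W}$. By Lemma 8 and (17), the action on $F(V_s\otimes W)$, conjugated by $J^0(s)^{-1}$, is admissible for the pair $FV,FW\in\mathcal C(U')$. So is the action on $(FV)_s\otimes FW$. Apply Proposition 9 and set $s=0$. We obtain an isomorphism of $U'$-modules
$$J_{V,W}=J^0_{V,W}N_{V,W}:FV\otimes FW\longrightarrow F(V\otimes W),\qquad N_{V,W}\text{ unitriangular}.\tag{19}$$

We use the following uniqueness statement, for $m\in\{2,3\}$.

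**Claim.** *Let $f:FV_1\otimes\dots\otimes FV_m\to F(W_1\otimes\dots\otimes W_m)$ be a module map. If every nonzero component of $f$ has $n_1<0$ or $n_m>0$, then $f=0$.*

Suppose $f\neq0$. The map $(J^0)^{-1}f$ has nonzero components in the same multidegrees as $f$. By Lemma 8, its part of highest level commutes with all $x'^{\,+}_{i,0}$ acting in the first factor and all $x'^{\,-}_{i,0}$ acting in the last. So does each multihomogeneous component of that part. By Lemma 1, any such nonzero component has $n_1\ge0$ and $n_m\le0$. This contradicts the hypothesis and proves the claim.

*Naturality.* Let $a:V_1\to W_1$ and $b:V_2\to W_2$ be module maps. Since $J^0$ is natural, the module map
$$F(a\otimes b)\,J_{V_1,V_2}-J_{W_1,W_2}\,(Fa\otimes Fb)$$
has only components with $n_1<0$. It vanishes by the claim.

*Associativity.* Consider the module maps
$$\Phi=J_{V_1\otimes V_2,V_3}\,(J_{V_1,V_2}\otimes1),\qquad\Psi=J_{V_1,V_2\otimes V_3}\,(1\otimes J_{V_2,V_3}).$$
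By (19), all components of $\Phi$ have $n_3\ge0$. Its part with $n_3=0$ is $J^0_{V_1\otimes V_2,V_3}(J_{V_1,V_2}\otimes1)$.

As in the proof of Lemma 8, $y_p$ acts on $V_1\otimes V_2$ as $y_p\otimes1+1\otimes y_p$ plus components with $n_1<0$. So this part of $\Phi$ equals $J^0_{13}J^0_{23}J^0_{12}$ plus components with $n_1<0$.

Likewise, all components of $\Psi$ have $n_1\le0$. Its part with $n_1=0$ equals $J^0_{12}J^0_{13}J^0_{23}$ plus components with $n_3>0$.

The three operators $J^0_{ab}$ commute. Hence every nonzero component of $\Phi-\Psi$ has $n_1<0$ or $n_3>0$. By the claim, $\Phi=\Psi$.

*Unit.* On the trivial module $\mathbf 1$, all $y_p$ and $x_p^\pm$ vanish, so $F\mathbf 1=\mathbf 1$. If $V$ or $W$ is $\mathbf 1$, then $J^0_{V,W}=1$, and the only unitriangular operator is the identity. So $J_{V,W}=1$.

This completes the proof. ∎

### Proof of the Corollary

(1) Take $U=U_q(L\mathfrak g)$ and $U'=U_q(L\mathfrak g^\sigma)$. The set $I\times q^{\mathbb Z}$ is the union of two blocks, which lie in different $\sigma$-orbits. Choose them as representatives, with the same labels and base points, in both models.

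The Hernandez–Leclerc categories consist of the modules whose $\ell$-weight labels are supported on one of these blocks, or on both, depending on the convention. In either convention, Proposition 7 shows that $F$ restricts to an equivalence between them. It is monoidal by the Theorem.

Since $\Upsilon'(\mathbf z,\mathbf w)=\prod_m\upsilon(\sigma^m\mathbf z,\mathbf w)$, the functor replaces each $\ell$-weight $\chi$ by $\prod_m\chi\circ\sigma^m$. This is the folding of $q$-characters that defines $\pi$.

(2) The normalized $R$-matrix $R(s)$ is the unique intertwiner $V_s\otimes W\to W\otimes V_s$ over $\mathbb C((s))$ that sends $v\otimes w$ to $w\otimes v$, where $v,w$ are highest weight vectors. Let $k\geq0$ be its pole order at $s=0$.

Apply $F$ to all truncations of $s^kR(s)$, conjugate by $J$, and pass to the limit using naturality and (17). The result is an intertwiner
$$(FV)_s\otimes FW\longrightarrow FW\otimes(FV)_s$$
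over $\mathbb C[[s]]$ that is nonzero modulo $s$. The top-degree spaces have rank one, and $J$ acts on them by units of $\mathbb C[[s]]$. So this intertwiner is a unit multiple of $s^kR'(s)$, where $R'$ is the normalized $R$-matrix of $(FV,FW)$. Hence $R'$ also has pole order $k$. ∎
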